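\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\bK}{{\mathbf K}} \nc{\bF}{{\mathbf F}}
\nc{\BG}{{\mathbb G}} \nc{\BA}{{\mathbb A}} \nc{\BC}{{\mathbb C}}
\nc{\BR}{{\mathbb R}} \nc{\BZ}{{\mathbb Z}} \nc{\BD}{{\mathbb D}}
\nc{\fg}{{\mathfrak g}} \nc{\fh}{{\mathfrak h}} \nc{\fl}{{\mathfrak l}}
\nc{\fs}{{\mathfrak s}} \nc{\fm}{{\mathfrak m}} \nc{\fc}{{\mathfrak c}}
\nc{\CB}{{\mathcal B}} \nc{\CC}{{\mathcal C}} \nc{\CE}{{\mathcal E}}
\nc{\CH}{{\mathcal H}} \nc{\CM}{{\mathcal M}} \nc{\CX}{{\mathcal X}}
\nc{\CZ}{{\mathcal Z}} \nc{\sL}{{\mathsf L}}
\nc{\Rep}{\on{Rep}_{\rm crit}} \nc{\Hom}{\on{Hom}} \nc{\End}{\on{End}}
\nc{\Ext}{\on{Ext}} \nc{\Ad}{\on{Ad}} \nc{\ad}{\on{ad}}
\nc{\ind}{\on{ind}} \nc{\jac}{\on{jac}} \nc{\gr}{\on{gr}}
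\nc{\Spec}{\on{Spec}} \nc{\Sl}{\on{Sl}}
\nc{\wh}{\widehat} \nc{\ol}{\overline} \nc{\eps}{\varepsilon}

\begin{document}

\title[Irreducible representations at the critical level]
{Irreducible representations at the critical level of reductive groups over a 2-dimensional local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any split reductive group over a $p$-adic field $\bK$. Gaitsgory and Kazhdan defined a category of representations of $G(\bK((t)))$ on pro-vector spaces. We classify its strict irreducible objects at the critical level, in every depth, by simple modules over certain Hecke algebras, and we prove that these algebras are finite over their centers. As a result, the admissible irreducible representations map onto a union of normal affine varieties, with finite fibers, and bijectively over the smooth locus. The non-admissible ones correspond to branches at infinity of these varieties, and Schur's lemma fails for them.
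\end{abstract}

\maketitle

\section{The result}

\ssec{Notation} \label{notation}

Let $\bK$ be a finite extension of ${\mathbb Q}_p$, with $p$ arbitrary, and $\psi$ a non-trivial additive character of $\bK$. Let $G$ be a split reductive group over $\bK$. We put $\bF=\bK((t))$, $\BG=G(\bF)$ and $\fg=\on{Lie}(G)\otimes\bF$, and denote by $G^n\subset G(\bK[[t]])$ the congruence subgroups.

A pro-object of an abelian category is {\it strict} if it can be given by a system with surjective transition maps, and {\it ordinary} if it is isomorphic to an object of the category itself. The three properties ``zero'', ``strict'' and ``ordinary'' can be read off from the images of the transition maps. Each of them is stable under extensions, preserved by exact functors, and reflected by exact faithful functors.

A {\it lattice} is an open bounded $\bK$-subspace $\fh\subset\fg$. Let $\Omega(\fh)$ be the line of invariant half-densities on ${\mathfrak a}/\fh$, divided by the same line for ${\mathfrak a}/\on{Lie}(G)[[t]]$, where ${\mathfrak a}$ is any large lattice. The determinantal central extension $\wh\BG$ of $\BG$ attached to the adjoint representation acts on the line bundle $\Omega$ over the set of lattices. The character by which the central $\bK^*$ acts is the {\it critical level}. We write $\Rep$ for the abelian category of representations of $\wh\BG$ of this level on pro-vector spaces, in the sense of \cite{GK}.

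A representation is called strict if its underlying pro-vector space is. We call it {\it admissible} if its coinvariants with respect to every $G^n$ are ordinary, cf. \cite{BK1}. Admissible representations are strict.

\ssec{}

It was proved in \cite{GK2} that for $G=SL_2$ the representation of $\BG$ induced from an irreducible cuspidal representation of $G(\bK)$ is irreducible. So non-trivial irreducible representations exist, and one would like to know all of them.

We will describe the strict irreducible objects of $\Rep$ for every $G$. The critical level is the one relevant to automorphic theory, since it is the level of half-densities on moduli of $G$-bundles. Strictness has to be assumed even for $G=1$: a maximal filter of non-zero subspaces of a vector space defines a simple pro-vector space, which need not be $\BC$.

\ssec{} \label{types}

We begin with the inducing subgroups. We use Bruhat--Tits theory over $\bF$ as in \cite{KP}. The extended building of a group $L$ is denoted by $\CB(L)$, its Moy--Prasad filtrations by $L_{x,s}$ and $\fl_{x,s}$, and the reductive quotient of $L_{x,0}$ by $\sL_x$. Since $\on{char}\bK=0$, all groups are tame and $\exp$ is defined on $\fg_{x,0+}$.

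Fix a non-degenerate invariant symmetric form on $\on{Lie}(G)$. For $\xi,\zeta\in\fg$, let $(\xi,\zeta)\in\bK$ be the constant term of its value, and put $\psi_\xi(\exp\zeta)=\psi((\xi,\zeta))$.

The semisimple part of $\xi\in\fg$ lies in $X_*(T)\otimes\ol\bF$ for some maximal torus $T$ over $\ol\bF$. Keeping only the terms in $\ol\bK\cdot t^{-r}$, we obtain an element $\xi^{[r]}$. It does not depend on $T$, and hence lies in $\fg$. Put $\xi^{\rm pol}=\sum_{r>0}\xi^{[r]}$, and call $\Gamma\in\fg$ {\it polar} if $\Gamma=\Gamma^{\rm pol}$.

Let $\Gamma$ be polar, $L$ its centralizer in $G_\bF$, and $x\in\CB(L)\subset\CB(G)$. We have $\fg=\bigoplus_{r\geq0}\fg^{(r)}$, where $\fg^{(0)}=\fl$ and, for $r>0$, the eigenvalues of $\ad\Gamma$ on $\fg^{(r)}$ have valuation $-r$. Consider the Lie algebras
$$\fh_x=\bigoplus_{r\geq0}\fg^{(r)}_{x,r/2},\qquad \fh_x^+=\bigoplus_{r\geq0}\fg^{(r)}_{x,(r/2)+}$$
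and the corresponding connected subgroups $H_x^+\subset H_x\subset G_{x,0}$. Then $\psi_\Gamma$ is an $H_x$-invariant character of $H_x^+$. Let $\CC_x=\CC_{\Gamma,x}$ be the category of smooth representations of $H_x$ on which $H^+_x$ acts by $\psi_\Gamma$.

For $\Pi\in\Rep$, the twist $\Pi\otimes\Omega(\fh_x)^{-1}$ is an inverse system of smooth representations of finite-dimensional quotients of $H_x$ (\cite{GK}, Sect. 2). Its $(H_x^+,\psi_\Gamma)$-coinvariants define an exact functor
$$r_x=r_{\Gamma,x}:\Rep\to\on{Pro}(\CC_x).$$
Its right adjoint $i_x$ is given by induction. (The construction of \cite{GK}, Sect. 3, is written for $G[[t]]$, and applies without change to any parahoric subgroup.)

\ssec{} \label{classes}

Call $\rho\in\CC_x$ {\it cuspidal} if its $(H^+_{x'},\psi_\Gamma)$-coinvariants vanish for all $x'\in\CB(L)$ close to $x$ with $H_{x'}\neq H_x$. Let $\rho$ be irreducible and cuspidal. Choose a maximal split torus $S\subset L$ whose apartment contains $x$. Let $A\subset S$ be the lift of the maximal split central torus of $\sL_x$, and put
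$$\BA=x+X_*(A)_\BR,\qquad d=\dim A.$$

The points $y\in\BA$ for which $A$ has a non-zero weight on $\fh_y/\fh_y^+$ form a locally finite union of hyperplanes. By cuspidality and the Stone--von Neumann theorem, $x$ lies on none of them. A fixed basis of characters of $G$ gives affine functions $\chi_j$ on $\CB(G)$, and we add the hyperplanes $\chi_j\in\BZ$. All these hyperplanes will be called {\it walls}. They cut $\BA$ into bounded {\it faces}; the open ones are {\it chambers}. The objects $H_y$, $\CC_y$, $r_y$, $i_y$ depend only on the face of $y$, and we index them by faces as well.

The centralizer $H^A$ of $A$ in $H_y$ is the same for all $y\in\BA$. For a chamber $C$ we have $H_C=H^AH_C^+$. Hence restriction to $H^A$ identifies all the $\CC_C$ with one category $\CC^A$.

Let $N\subset L(\bF)$ be the stabilizer of the pair $(A,\BA)$, and $W=N/(N\cap H^A)$. The elements $t^\lambda$, $\lambda\in X_*(A)$, form a normal subgroup $\Lambda\subset W$ of finite index. It commutes with $H^A$ and acts on $\BA$ as a lattice of translations.

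Let $X$ be the variety of all unramified twists of $N$-conjugates of $\rho$, and $\fc\subset\CC^A$ the corresponding finite product of Bernstein blocks. The $\BG$-conjugacy class $\fs$ of $(\Gamma,A,\BA,\fc)$ will be called an {\it inertial class of rank $d$}. Put
$$B=\BC[X],\qquad R=B^W,\qquad \CX_\fs=\Spec R.$$

Choose a finitely generated projective generator $\Sigma$ of $\fc$, extended to a representation of $NH^A$ which is trivial on $\Lambda$. One obtains such a $\Sigma$ from any finitely generated projective generator by induction from $\Lambda H^A$. The Hecke algebra of $\fs$ is
$$\CH=\CH_\fs=\End\Big(\bigoplus_C\, i_C(\Sigma)\Big),$$
where $C$ runs over representatives of the chambers modulo $\Lambda$. Its center $Z$ does not depend on the choices. We put $\CZ_\fs=\Spec Z$.

We will see that $R\subset Z$. For a maximal ideal $\fm\subset R$ let $\wh R_\fm$ be the completion. A {\it branch at infinity} of $\CZ_\fs$ is a maximal ideal of some $Z\otimes_R\wh R_\fm$ which does not contain $\fm$. Geometrically, it is a formal punctured curve in $\CZ_\fs$ without a limit, whose projection to $\CX_\fs$ is non-constant and tends to $\fm$.

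Our main result is the following.

\begin{thm} \label{main}
For an inertial class $\fs$ of rank $d$, the scheme $\CZ_\fs$ is a normal affine variety, possibly disconnected, of pure dimension $2d$ and with rational singularities. It maps onto $\CX_\fs$ with fibers of pure dimension $d$. Moreover:

\smallskip

\noindent{\em(1)} There is a canonical surjection with finite fibers
$$\{\text{admissible irreducible objects of }\Rep\}/\!\simeq\ \longrightarrow\ \bigsqcup_\fs\,\CZ_\fs(\BC).$$
The fiber over every smooth point consists of one element.

\smallskip

\noindent{\em(2)} The strict irreducible objects which are not admissible map, with finite fibers, onto the set of branches at infinity of the $\CZ_\fs$. Such branches exist whenever $d>0$.

\smallskip

\noindent{\em(3)} If $\Pi$ is strict and irreducible, then $\End(\Pi)=\BC$ when $\Pi$ is admissible, and $\End(\Pi)\simeq\BC((u))$ otherwise.
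\end{thm}

\ssec{}

Two special cases place this theorem in context. Let $G$ be semisimple and $\Gamma=0$. If $H_x=G(\bK[[t]])$, then $d=0$ and $W=1$, and the corresponding irreducible object is $i_x(\rho)$. This is the critical level version of the representation studied in \cite{GK2}. If $H_x$ is an Iwahori subgroup and $\rho$ is trivial, then $\CH_\fs$ is, up to Morita equivalence, the double affine Hecke algebra at the critical level, by \cite{Ka}, \cite{GK}, \cite{GK1}. Its center was studied by Oblomkov \cite{Ob}, and $\CZ_\fs$ is the Calogero--Moser space, which Braverman and Kazhdan relate to Hecke eigenvalues in \cite{BK2}. In positive depth, irreducible representations of $PGL_2$ and $GL_2$ of level zero were constructed in \cite{BK1}, together with a conditional converse.

Our groups $H_x$ are modelled on those of Yu \cite{Yu}. The argument of Sect. \ref{proof descent} adapts those of Moy--Prasad \cite{MP} and Fintzen \cite{Fi}; see \cite{Ya} for a categorical analog. The description of Hecke algebras by chambers follows \cite{Mo} and \cite{AFMO}, and the resolution of Sect. \ref{resolution} is an analog of the one in \cite{OS}.

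\medskip

We will obtain Theorem \ref{main} from the next two statements. Put $\wh\CH_{\fs,\fm}=\CH_\fs\otimes_R\wh R_\fm$.

\begin{thm} \label{equiv}
The category of objects of $\Rep$ of finite length with strict irreducible constituents is anti-equivalent to the direct sum, over all pairs $(\fs,\fm)$, of the categories of $\wh\CH_{\fs,\fm}$-modules of finite length. A strict irreducible object is admissible if and only if the corresponding module is finite-dimensional.
\end{thm}

\begin{thm} \label{center}
The algebra $\CH_\fs$ has global dimension $2d$ and is a finite module over $Z$. The scheme $\CZ_\fs$ and its map to $\CX_\fs$ have the geometric properties listed in Theorem \ref{main}. Over the smooth locus of $\CZ_\fs$, the algebra $\CH_\fs$ is Azumaya.
\end{thm}

\ssec{}

Let us deduce Theorem \ref{main}. The algebra $\wh\CH_{\fs,\fm}$ is a finite faithful module over $\wh Z=Z\otimes_R\wh R_\fm$. So taking central characters maps its simple modules onto the maximal ideals of $\wh Z$, with finite fibers.

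The maximal ideals containing $\fm$ are the points of $\CZ_\fs(\BC)$ over $\fm$. The corresponding simple modules are finite-dimensional, so their endomorphisms are scalars. At an Azumaya point there is only one of them.

For any other maximal ideal, the residue field ${\mathbf k}$ is a finitely generated $\wh R_\fm$-algebra. By the theorem of Artin and Tate, the image of $\wh R_\fm$ in ${\mathbf k}$ is one-dimensional, and ${\mathbf k}$ is finite over its field of fractions. Thus ${\mathbf k}\simeq\BC((u))$, and the simple modules are infinite-dimensional. Their endomorphism rings are finite-dimensional division algebras over $\BC((u))$. Every such algebra is a field isomorphic to $\BC((u))$.

Finally, let $d>0$ and $0\neq f\in\fm$. The generic fiber of $\CZ_\fs\to\CX_\fs$ has positive dimension, so $1-fz$ vanishes at a point of it for some $z\in Z$. Then $1-fz$ is not a unit of $\wh Z$, and any maximal ideal containing it is a branch at infinity.

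\section{The key propositions}

In this section we state three propositions and derive Theorem \ref{equiv} from them.

\ssec{} \label{bernstein}

We first recall what is known about $\CC_x$. We have $H_x/H_x^+=\sL_x\ltimes V_x$, where $V_x$ is a vector space with the symplectic form $(\Gamma,[\cdot,\cdot])$.

Let $x$ lie in the apartment of $S$, let $\nu\in X_*(S)_\BR$, and put $x'=x+\eps\nu$ for a small $\eps>0$. Then $H_x^+\subset H_{x'}^+\subset H_{x'}\subset H_x$. Modulo $H_x^+$, the two middle groups are the parts of $\sL_x\ltimes V_x$ on which $\nu$ has positive and non-negative weights, respectively. Taking $(H^+_{x'},\psi_\Gamma)$-coinvariants and twisting by $\Omega(\fh_x)\otimes\Omega(\fh_{x'})^{-1}$, we get a functor $\jac^x_{x'}:\CC_x\to\CC_{x'}$. Let $\ind^x_{x'}$ be its right adjoint. Then
$$r_{x'}=\jac^x_{x'}\circ\, r_x,\qquad i_{x'}=i_x\circ\ind^x_{x'}.$$

By the Stone--von Neumann theorem, tensoring with the Weil representation of $V_x$ identifies the genuine representations of a finite central extension of $\sL_x(\bK)$ with $\CC_x$. The $V_x^{\nu>0}$-coinvariants of the Weil representation are, up to a character, the Weil representation of $V_x^{\nu=0}$. So $\jac$ and $\ind$ become, up to a twist, the usual Jacquet and parabolic induction functors, and $\ind$ agrees with compact induction. Bernstein's theory (\cite{BD}; see \cite{FP} for covering groups) gives the following facts, in the notation of Sect. \ref{classes}.

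\smallskip

\noindent(B1) $\fc$ is a direct factor of $\CC^A$, the variety $X$ is smooth of pure dimension $d$, and $\CE=\End_{H^A}(\Sigma)$ is an Azumaya algebra over $B$.

\smallskip

\noindent(B2) For $y\in\ol C$, the object $\ind_C^y(\Sigma)$ is a finitely generated projective generator of a finite product of blocks of $\CC_y$. These blocks have global dimension $d$, and $\jac^y_C$ is faithful on them.

\smallskip

\noindent(B3) For $\rho$ in a Zariski dense subset of $X$, all the $\ind^y_C(\rho)$ are irreducible.

\smallskip

We will also use the following remark. Let $U\subset U'$ be open pro-unipotent subgroups of $\BG$, and $\chi$ a smooth character of $U'$. If the coinvariants $\Pi_{U,\chi}$ are zero, strict or ordinary, then so are $\Pi_{U',\chi}$. Indeed, by nilpotence we may assume that $U$ is normal in $U'$, and then the second object is obtained from the first by an exact functor.

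\ssec{}

Let $\fh_x$ and $\fh_y$ be attached to two polar elements, possibly different. For $g\in\BG$ put
\begin{equation} \label{length}
\ell(g)=\dim\fh_x/(\fh_x\cap\Ad_g\fh_y)+\sum_j\big|\lfloor\chi_j(x)\rfloor-\lfloor\chi_j(gy)\rfloor\big|.
\end{equation}
Now fix an inertial class. For $g=1$ and $x\in C'$, $y\in C$ we denote this number by $\ell(C',C)$. It counts the walls separating the two chambers, each with a positive multiplicity that depends only on the wall.

\begin{prop} \label{mackey}
Let $\rho\in\fc$ and let $C$ be a chamber. Then $i_C(\rho)$ is strict, and:

\smallskip

\noindent{\em(1)} $r_{\Gamma',x}\,i_C(\rho)=0$ unless $\Gamma'$ is conjugate to $\Gamma$.

\smallskip

\noindent{\em(2)} For $x\in\CB(L)$, the pro-object $r_x\,i_C(\rho)$ is given by a surjective system $F_n(\rho)$, $n\geq0$. The functors $F_n$ are exact and commute with direct sums. Each $F_n(\rho)$ is a finite extension of objects $\ind^x_{gC'}({}^g\rho)$, where $g\in L(\bF)$ and $C'$ is a chamber with $x\in g\ol{C'}$.

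\smallskip

\noindent{\em(3)} If $x$ lies in a chamber $C'$, the kernel of $F_n(\rho)\to F_{n-1}(\rho)$ is the direct sum of the ${}^w\rho$ over the $w\in W$ with $\ell(C',wC)=n$. Here $F_{-1}=0$.
\end{prop}

\begin{prop} \label{descent}
{\em(1)} If $\Pi\in\Rep$ is strict and non-zero, then $r_{\Gamma,x}(\Pi)\neq0$ for some pair $(\Gamma,x)$.

\smallskip

\noindent{\em(2)} Let $\Pi$ be a subquotient of a finite direct sum of objects $i_C(\rho)$, $\rho\in\fc$. If $r_C(\Pi)$ is zero (resp., strict, ordinary) for every chamber $C$, then $\Pi$ is zero (resp., strict, admissible).
\end{prop}

\ssec{}

It is convenient to view $\CH$ as a category whose objects are all the chambers, with $\CH(C',C)=\Hom(i_C\Sigma,i_{C'}\Sigma)$.

Elements of $i_C\Sigma$ are represented by $H_C$-equivariant functions $\phi$ on $\BG$, with $\phi(g)\in\Sigma\otimes\Omega(\Ad_g\fh_C)$. For $\dot w\in N$ the formula $(\dot w\phi)(g)=\dot w\cdot\phi(g\dot w)$ defines an isomorphism $w\in\CH(wC,C)$. It depends only on the image $w\in W$, and is multiplicative in $w$. In particular, $\Lambda$ commutes with $\CE\subset\CH(C,C)$. This is where the critical level is used.

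For a face $\sigma$, let $\CH_\sigma\subset\CH$ be the subcategory whose objects are the chambers adjacent to $\sigma$, with $\CH_\sigma(C',C)=\Hom(\ind_C^\sigma\Sigma,\ind_{C'}^\sigma\Sigma)$. Let $W_\sigma\subset W$ be the image of $N\cap H_\sigma$. It fixes $\sigma$ pointwise and acts faithfully on $A$.

\begin{prop} \label{graded}
The subspaces $\Hom(F_n\Sigma,\Sigma)\subset\CH(C',C)$ form an exhaustive multiplicative filtration, and $R$ is central in $\CH$. There are elements $\tau_{C',C}\in\gr\CH(C',C)$ of degree $\ell(C',C)$, commuting with $\CE$, such that:

\smallskip

\noindent{\em(1)} The $\tau_{C',wC}\,w$ for $w\in W$ form a basis of $\gr\CH(C',C)$ over $\CE$. Those with $w\in W_\sigma$ form a basis of $\gr\CH_\sigma(C',C)$.

\smallskip

\noindent{\em(2)} $w\,\tau_{C',C}\,w^{-1}=\tau_{wC',wC}$.

\smallskip

\noindent{\em(3)} The product $\tau_{C'',C'}\tau_{C',C}$ equals $\tau_{C'',C}$ if $\ell(C'',C')+\ell(C',C)=\ell(C'',C)$, and vanishes otherwise.
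\end{prop}

\ssec{}

Let us prove Theorem \ref{equiv}. For a pair $(\fs,\fm)$ put
$$\Sigma_\fm=\Sigma\otimes_RH^d_\fm(R),\qquad I=I_{\fs,\fm}=\bigoplus_{C\bmod\Lambda}i_C(\Sigma_\fm),\qquad\BD=\BD_{\fs,\fm}=\Hom(-,I).$$
The local cohomology module $B\otimes_RH^d_\fm(R)=H^d_\fm(B)$ is the sum of the injective hulls of the residue fields of $B$ over $\fm$. By (B1), $\Sigma_\fm$ is injective and Artinian. Its irreducible subquotients are the points of $X$ over $\fm$, and each of them embeds into it. Since $r_C$ is exact, $I$ is injective and $\BD$ is exact.

The object $F_n(\Sigma)$ is finitely generated and projective. The action of $R$ on it by functoriality agrees with the action through the center of $\fc$, because $R$ is central in $\CH$. As $F_n(\Sigma_\fm)=F_n(\Sigma)\otimes_RH^d_\fm(R)$, Matlis duality gives
$$\Hom(F_n\Sigma_\fm,\Sigma_\fm)=\Hom(F_n\Sigma,\Sigma)\otimes_R\wh R_\fm.$$
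Hence the natural map $\wh\CH_{\fs,\fm}\to\End(I)$ is an isomorphism. This algebra is Noetherian by Theorem \ref{center}, whose proof does not use Theorem \ref{equiv}.

We make three observations.

\smallskip

(a) {\it Every subquotient $\Pi$ of $I^{\oplus a}$ is strict, and $\BD(\Pi)\neq0$ if $\Pi\neq0$.} Indeed, $r_C(\Pi)$ is a system of Artinian objects supported over $\fm$, by Proposition \ref{mackey}(3). So it is strict, and if it is non-zero, it maps non-trivially to $\Sigma_\fm$. Now apply Proposition \ref{descent}(2).

\smallskip

(b) {\it Every strict irreducible $\Pi$ embeds into some $I_{\fs,\fm}$.} By Proposition \ref{descent}(1), some $r_{\Gamma,x}(\Pi)$ has a non-zero quotient in $\CC_x$. Applying Jacquet functors, we may assume that this quotient is cuspidal. One of its irreducible subquotients defines a pair $(\fs,\fm)$, and by injectivity the quotient maps non-trivially to $\Sigma_\fm$.

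\smallskip

(c) {\it $\Hom(I_{\fs,\fm},I_{\fs',\fm'})=0$ for distinct pairs.} This follows from parts (1) and (2) of Proposition \ref{mackey}, since by (B2) the object $\ind^x_{gC'}({}^g\rho)$ has no cuspidal subquotients unless $H_x=H_{gC'}$.

\ssec{}

Let $V$ be a $\wh\CH_{\fs,\fm}$-module of finite length. A finite presentation of $V$ gives a map $I^{\oplus a}\to I^{\oplus b}$. Its kernel $\Pi(V)$ satisfies $\BD(\Pi(V))=V$ and $\Hom(\Pi,\Pi(V))=\Hom(V,\BD(\Pi))$. By (a), $\Pi(V)$ has finite length and strict constituents.

If $\Pi$ is irreducible, then $\BD(\Pi)$ is simple or zero, because $I$ is injective. Hence, by (b) and (c), for $\Pi$ of finite length with strict constituents we have a map to a finite sum
$$\Pi\to\bigoplus_{\fs,\fm}\Pi(\BD_{\fs,\fm}(\Pi)).$$
It becomes an isomorphism under every $\BD_{\fs,\fm}$, so it is an isomorphism by (b). This proves the equivalence.

Now let $\Pi\subset I$ be irreducible. If $\BD(\Pi)$ is finite-dimensional, the surjective systems $r_C(\Pi)$ stabilize, and $\Pi$ is admissible by Proposition \ref{descent}(2). Conversely, let $\Pi$ be admissible. By the remark in Sect. \ref{bernstein}, each $r_C(\Pi)$ is ordinary, and hence Artinian. So the simple module $\BD(\Pi)$ is finitely generated over $\wh R_\fm$. By Nakayama's lemma it is killed by $\fm$, and so it is finite-dimensional.

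\section{Proof of Proposition \ref{mackey}}

\ssec{} \label{strata}

We start with a construction that will also be used in the next section. A {\it stratum} is a triple $(\Gamma,x,s)$, where $(\Gamma,x)$ is as in Sect. \ref{types}, $s\geq0$, and $\Gamma^{[r]}=0$ for $r\leq s$. It defines a normal subgroup of $H_x$:
$$U(\Gamma,x,s)=\exp\Big(\fl_{x,s+}\oplus\bigoplus_{r>0}\fg^{(r)}_{x,(r/2)+}\Big).$$
Thus $U(\Gamma,x,0)=H_x^+$ and $U(0,x,s)=G_{x,s+}$. For $x$ in an apartment, these groups, as well as $H_x$ and $G_{x,0}$, are constant on the faces of a locally finite rational arrangement in the space of pairs $(x,s)$. So we may assume that $x$ and $s$ are rational when needed.

Let $s>0$, and consider the spaces
$$\Xi=\fl_{x,-s}/\fl_{x,-s/2}\ \twoheadrightarrow\ \ol\Xi=\fl_{x,-s}/\fl_{x,(-s)+}.$$
The first is dual to the vector group $L_{x,(s/2)+}/L_{x,s+}$. Therefore a smooth representation of $H_x$ on which $U(\Gamma,x,s)$ acts by $\psi_\Gamma$ is the space of compactly supported sections of an $L_{x,0}$-equivariant sheaf on $\Xi$. The group $L_{x,(s/2)+}$ acts on the stalk at $\xi$ by $\psi_{\Gamma+\xi}$.

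\begin{lem} \label{slice}
Let $\xi\in\fl_{x,-s}$. Put $\gamma=\xi^{[s]}$, and let $L'$ be its centralizer in $L$.

\smallskip

\noindent{\em(1)} We have $\gamma\in\fl_{x,-s}$ and $x\in\CB(L')$. In $\ol\Xi$ we have $\ol\xi=\ol\gamma+\ol\eta$, where $\eta\in\fl'_{x,-s}$ has only positive weights for a cocharacter $\nu$ of a maximal split torus of $L'$ whose apartment contains $x$.

\smallskip

\noindent{\em(2)} The $\sL_x$-orbit of $\ol\gamma$ is closed, and $\sL'_x$ is the identity component of its stabilizer. The elements $\ol\xi$ for which $\gamma$ has prescribed eigenvalues in a faithful representation of $G$ form finitely many $\sL_x(\bK)$-orbits.

\smallskip

\noindent{\em(3)} Let $\Sl\subset\Xi$ be the image of $\gamma+\eta+\fl'_{x,(-s)+}$. The action map identifies $L_{x,0+}\times^{L'_{x,0+}L_{x,s/2}}\Sl$ with the fiber of $\Xi$ over $\ol\xi$.
\end{lem}

\begin{proof}
Pass to a finite extension of $\bF$ which contains $t^s$, splits $L$, and makes $x$ hyperspecial. Let $\xi_0$ be the semisimple part of the reduction of $t^s\xi$. After conjugating by the first congruence subgroup, $t^s\xi$ commutes with the constant element $\xi_0$. Their difference is then topologically nilpotent, so $\gamma=t^{-s}\xi_0$. This proves the first assertion of (1), and shows that $\ol\gamma$ is the semisimple part of $\ol\xi$.

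Over $\ol\bK$, the space $\ol\Xi$ is a graded piece of the Lie algebra of the new reductive quotient, for the cyclic grading given by inertia, and $\sL_x$ is the group of degree zero. By \cite{Vi}, semisimple orbits in $\ol\Xi$ are closed, nilpotent ones have $0$ in their closure, and each adjoint orbit meets $\ol\Xi$ in finitely many orbits. The rest of (1) follows by applying Kempf's theorem \cite{Ke} to $\sL'_x$ and the nilpotent part of $\ol\xi$. Part (2) follows from the finiteness of Galois cohomology over $\bK$.

For (3), write $\fl=\fl'\oplus[\gamma,\fl]$. The operator $\ad(\gamma+\eta)$ maps the graded piece of degree $v$ of the second summand bijectively onto that of degree $v-s$. Successive approximation over $0<v<s/2$ gives a polynomial inverse of the action map.
\end{proof}

\begin{lem} \label{compact}
Let $(\Gamma',x,s')$ be a stratum, with group $H'_x$. Let $\rho$ be a smooth representation of $H'_x$ on which $U(\Gamma',x,s')$ acts by $\psi_{\Gamma'}$. Then the smooth and the compact inductions of $\rho$ to $G_{x,0}$ coincide.
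\end{lem}

\begin{proof}
We use induction on the number of non-zero terms $\Gamma'^{[r]}$. If there are none, $H'_x=G_{x,0}$. Otherwise write $\Gamma'=\Gamma+\gamma$, where $\gamma=\Gamma'^{[s]}\neq0$ and $s$ is minimal. The group $U(\Gamma,x,s)$ acts by $\psi_\Gamma$ on the induction of $\rho$ to $H_x$. So it suffices to treat this induction.

We have $H_x/H'_x=L_{x,0}/L'_{x,0}L_{x,s/2}$. As a sheaf on $\Xi$, the representation $\rho$ is supported on the slice $\Sl$ with $\eta=0$. A vector $\phi$ of the smooth induction has compact support in $\Xi$, and $\phi(g)\neq0$ only if $g\cdot\Sl$ meets this support. By parts (2) and (3) of Lemma \ref{slice}, the map $L_{x,0}\times^{L'_{x,0}L_{x,s/2}}\Sl\to\Xi$ is proper. Hence $\phi$ has compact support modulo $H'_x$.
\end{proof}

\begin{lem} \label{polar}
If $\xi\in\Gamma+(\fh_x^+)^\perp$, then $\xi^{\rm pol}$ is $H_x$-conjugate to $\Gamma$.
\end{lem}

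\begin{proof}
For $v\geq0$ let $P_v=\Gamma+\fl_{x,0}+\bigoplus_{r>0}\fg^{(r)}_{x,v-r/2}$, so that $\xi\in P_0$. If $\xi\in P_v$, choose $\zeta\in\bigoplus_{r>0}\fg^{(r)}_{x,v+r/2}$ with $\xi+[\zeta,\Gamma]\in\fl$. We have $[\fg^{(r)},\fg^{(r')}]\subset\fg^{(r)}$ for $r'<r$, and $[\fg^{(r)},\fg^{(r)}]\subset\bigoplus_{r'\leq r}\fg^{(r')}$. It follows that $\Ad_{\exp\zeta}\xi\in P_{v+r_0/2}$, where $r_0$ is the least $r>0$ with $\fg^{(r)}\neq0$.

In the limit, $\xi$ is conjugated into $\Gamma+\fl_{x,0}$. Elements of $\fl_{x,0}$ commute with $\Gamma$ and have integral eigenvalues, so they do not change the polar part.
\end{proof}

\ssec{}

We turn to the proposition. Fix $y\in C$ and a pair $(\Gamma',x)$, whose groups we denote by $H_x$ and $H_x^+$. The function \eqref{length} on $\BG/H_y$ is the dimension of the $H_x$-orbit plus a locally constant term. So the sets $Y_n=\{\ell\leq n\}$ are closed, and all $H_x$-orbits in $Y_n-Y_{n-1}$ are closed in it. The $Y_n$ are cofinal with the preimages of the finite unions of Schubert varieties in $\BG/G_{y,0}$.

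By Lemma \ref{compact}, $i_y(\rho)$ is the inverse system of the spaces of compactly supported sections over $Y_n$ of the equivariant sheaf with fiber $\rho\otimes\Omega(\fh_y)$. In particular, it is strict. We let $F_n(\rho)$ be the result of applying $r_x$ to the $n$-th space.

Call $gH_y$ {\it relevant} if $\Gamma'-\Ad_g\Gamma$ is orthogonal to $\fh_x^+\cap\Ad_g\fh_y^+$. We claim that the sections over a locally closed invariant set without relevant points have zero $(H_x^+,\psi_{\Gamma'})$-coinvariants.

Stratifying, we may assume that the codimension of $\fh_x^+\cap\Ad_g\fh_y^+$ in $\fh_x^+$ is constant, so that this space varies continuously. Let $\phi$ be a section. Each point of its support is fixed by an element of $H_x^+$ that acts on the stalk by a scalar different from its value under $\psi_{\Gamma'}$. By compactness, these elements can be taken in one compact open subgroup of a finite-dimensional quotient of $H_x^+$. The $\psi_{\Gamma'}$-twisted average of $\phi$ over this subgroup vanishes on the support of $\phi$, and hence everywhere. This proves the claim.

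If $gH_y$ is relevant, then $\Gamma'+(\fh_x^+)^\perp$ meets $\Ad_g(\Gamma+(\fh_y^+)^\perp)$. By Lemma \ref{polar}, some element of $H_xgH_y$ conjugates $\Gamma$ to $\Gamma'$. This proves (1).

From now on $\Gamma'=\Gamma$. Then every relevant orbit has a representative in $L(\bF)$. By the affine Bruhat decomposition for $L$, there are finitely many of them in $Y_n$. Thus the kernel of $F_n\to F_{n-1}$ is the direct sum of the contributions of the relevant orbits with $\ell=n$.

\ssec{} \label{orbit}

Let us compute the contribution of $g\in L(\bF)$. Put $z=gy$, choose an apartment of $L$ containing $x$ and $z$, and set
$$\nu=z-x,\qquad x'=x+\eps\nu,\qquad z'=z-\eps\nu.$$
The superscripts $<,0,>$ will refer to the weights of $\nu$. We have $\fh_z^<\subset\fh_x^{+,<}$, $\fh_z^0=\fh_x^0$ and $\fh_x^>\subset\fh_z^{+,>}$. The Iwahori decomposition gives $H_x\cap H_z=H_z^<H_x^0H_x^>$. Hence
$$(H_x\cap H_z)H_x^+=H_{x'},\qquad(H_x^+\cap H_z)H_z^+=H^+_{z'},$$
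and restriction to $H_x^0$ identifies $\CC_{x'}$ with $\CC_{z'}$. Integration against $\psi_\Gamma$ over $H_x^+/(H_x^+\cap H_z)$ identifies the contribution with
\begin{equation} \label{contribution}
\ind^x_{x'}\,\jac^z_{z'}({}^g\rho),
\end{equation}
twisted by the inverse of the line of half-densities on $\fh_x^{+,<}/\fh_z^<\oplus\fh_z^{+,>}/\fh_x^>$.

This line is canonically trivial. Indeed, consider the $L(\bF)$-invariant pairing on $\fg$ equal to $(\xi,\zeta)$ on $\fl$ and to $(\Gamma,[\xi,\zeta])$ on $\fl^\perp$. For every point of $\CB(L)$, the annihilator of $\fh$ is $\fh^+$. So the two summands are dual, and we take the self-dual Haar measure.

Multiplying $g$ on the right by $L_{y,0}$, we may assume that our apartment is that of $gSg^{-1}$. Since $\rho$ is cuspidal, \eqref{contribution} vanishes unless $H_{z'}=H_z$. In that case $x\in g\BA$ and $x'\in gC'$ for a chamber $C'$. This proves (2).

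Suppose, moreover, that $x$ lies in a chamber of $\BA$. Then $\fh_x/\fh_x^+$ and $\fh_z/\fh_z^+$ have the same dimension, so $H_{x'}=H_x$. Multiplying $g$ on the left by $L_{x,0}$, we may assume that it normalizes $S$. Then $gAg^{-1}$ is central in $\sL_x$, so it equals $A$, and $g\in N$.

Every $g\in N$ contributes ${}^g\rho$. Its orbit is a homogeneous space of $H_x^+$ whose tangent space has no zero weight for $A$. So $gH_y$ is the only point of this orbit fixed by $X_*(A)\otimes\bK^*$. Therefore distinct elements of $W=N/(N\cap H_y)$ give distinct orbits, which proves (3).

\section{Proof of Proposition \ref{descent}} \label{proof descent}

\ssec{}

Fix $\Pi$, and let (P) be one of the properties ``zero'', ``strict'', ``ordinary''. Let $\Pi(\Gamma,x,s)$ be the coinvariants of $\Pi$ with respect to $U(\Gamma,x,s)$ and $\psi_\Gamma$. Call the stratum {\it bad} if they fail (P). Our aim is to pass from any bad stratum to one with $s=0$.

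For $s>0$ we view $\Pi(\Gamma,x,s)$ as a system of sheaves on $\Xi$. By its {\it fiber} at $\ol\xi\in\ol\Xi$ we mean the system of compactly supported sections over the preimage of $\ol\xi$.

\begin{lem} \label{step}
If the fiber of $\Pi(\Gamma,x,s)$ at $\ol\xi$ fails {\em(P)}, there is a bad stratum $(\Gamma+\xi^{[s]},x',s')$ with $s'<s$.
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{slice}. The element $\Gamma'=\Gamma+\gamma$ is polar with centralizer $L'$; let $\fg=\bigoplus\fg'^{(r)}$ be its decomposition. By Lemma \ref{slice}(3), the fiber is compactly induced from the sections over $\Sl$, so the latter fail (P). These sections are the coinvariants of $\Pi$ for the character $\chi=\psi_{\Gamma'+\eta}$ of the group
$$U_1=\exp\Big(\fl'_{x,s}\oplus\bigoplus_{r>0}\fg'^{(r)}_{x,(r/2)+}\Big).$$

Replacing $(r/2)+$ by $r/2$, we get a group which acts on $\Pi_{U_1,\chi}$ through the Heisenberg group of the form $(\Gamma'+\eta,[\cdot,\cdot])$ on $V'_x$. This form is non-degenerate, since $\eta$ only affects the summand $r=s$, where $\ad(\ol\gamma+\ol\eta)$ is invertible. The subspace on which $\nu$ has positive weights is isotropic, since $\Gamma'+\eta$ has no negative weights. Let $U_2\supset U_1$ be the preimage of this subspace. By the Stone--von Neumann theorem, passing from $(U_1,\chi)$- to $(U_2,\chi)$-coinvariants is exact and faithful. So $\Pi_{U_2,\chi}$ fails (P).

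Take $x'=x+\eps\nu$ and $s'=s-\eps$. For small $\eps$ we have $U(\Gamma',x',s')\subset U_2$. Also $\eta\in\fl'_{x',-s'}$, so $\chi$ restricts to $\psi_{\Gamma'}$ on this subgroup. By the remark in Sect. \ref{bernstein}, the stratum $(\Gamma',x',s')$ is bad.
\end{proof}

\ssec{} \label{iteration}

Assume that $\Pi$ satisfies the following condition:

\smallskip

\noindent$(*)$ For every bad stratum with $s>0$, some fiber fails (P).

\smallskip

Start with a bad stratum. Keeping $\Gamma$, we can make $s$ minimal. Indeed, $U(\Gamma,x,s)\subset U(\Gamma,x',s')$ for $(x',s')$ near $(x,s)$, so the bad pairs $(x,s)$ in an apartment form a closed set, and $L(\bF)$ acts cocompactly on $\CB(L)$.

If the minimal $s$ is positive, apply Lemma \ref{step}. By minimality, $\xi^{[s]}\neq0$. Hence $s\in\frac1{n!}\BZ$, where $n$ is the dimension of a faithful representation of $G$. Repeating this, we reach a bad stratum $(\Gamma'',x'',0)$ after finitely many steps, that is, $r_{\Gamma'',x''}(\Pi)$ fails (P). Note that the terms of the polar element, once added, are never changed.

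Condition $(*)$ holds if $\Pi$ is strict and (P) is ``zero''. Indeed, a non-zero strict system surjects onto a non-zero sheaf, and the latter has a non-zero stalk. Since $\Pi\neq0$ implies $\Pi_{G^n}\neq0$ for some $n$, this proves part (1).

\ssec{}

For part (2), let $\Pi$ be a subquotient of a finite sum $I$ of objects $i_C(\rho)$. Denote the polar element of our inertial class by $\Gamma_0$. We check $(*)$ for all three properties.

Suppose that the fiber of $I(\Gamma,x,s)$ at $\ol\xi$ is non-zero. Apply Lemma \ref{step} and Sect. \ref{iteration} to the strict object $I$. We obtain $(\Gamma'',x'')$ with $r_{\Gamma'',x''}(I)\neq0$ and $\Gamma''^{[s]}=\xi^{[s]}$. By Proposition \ref{mackey}(1), $\xi^{[s]}$ is conjugate to $\Gamma_0^{[s]}$. By Lemma \ref{slice}(2), $I(\Gamma,x,s)$ is therefore supported over finitely many orbits in $\ol\Xi$.

The same is then true of $\Pi(\Gamma,x,s)$. So it has a finite filtration whose quotients are compactly induced from fibers. This gives $(*)$.

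Now let all $r_C(\Pi)$ have (P), and let $x\in\CB(L)$. By Proposition \ref{mackey}(2) and (B2), the terms of $r_x(\Pi)$ lie in a product of blocks on which the sum of the functors $\jac^x_{gC'}$ is faithful. Finitely many of these functors suffice, because there are finitely many $H_x$-conjugacy classes of subgroups $H_{x'}\subset H_x$. They take $r_x(\Pi)$ to the objects ${}^gr_{C'}(\Pi)$. So $r_x(\Pi)$ has (P).

Together with Proposition \ref{mackey}(1), this shows that no stratum with $s=0$ is bad. By Sect. \ref{iteration}, no stratum at all is bad. In particular, every $\Pi_{G^n}$ has (P). Since $\Pi$ is the limit of the surjective system $\Pi_{G^n}$, part (2) follows.

\section{Proof of Proposition \ref{graded}}

\ssec{}

By adjunction, $\CH(C',C)$ is the union of the spaces $\Hom(F_n\Sigma,\Sigma)$. An operator has degree $\leq n$ if the value at $1$ of the image of $\phi$ depends only on $\phi|_{Y_n}$. The function \eqref{length} is subadditive, so the filtration is multiplicative.

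Let $\tau_{C',C}$ be given by the integral of Sect. \ref{orbit} over the orbit of $1$. It commutes with $\CE$ and satisfies (2), since it is canonical. As $\Sigma$ is projective, the first half of (1) follows from Proposition \ref{mackey}(3). The elements of $\CH_\sigma(C',C)$ are the operators supported on the closed subset $H_\sigma/H_C$, and the same argument for this subset gives the second half.

Suppose that the lengths in (3) add up. Then no wall is crossed twice. Looking at each weight space of $A$ in each $\fg^{(r)}$, we find
$$\fh_{C''}\cap\fh_C\subset\fh_{C'}=(\fh_{C''}\cap\fh_{C'})+(\fh_{C'}\cap\fh_C).$$
So $H_{C''}/(H_{C''}\cap H_C)$ fibers over $H_{C''}/(H_{C''}\cap H_{C'})$ with fiber $H_{C'}/(H_{C'}\cap H_C)$. The self-dual measures are compatible with this fibration, and $\tau_{C'',C'}\tau_{C',C}=\tau_{C'',C}$ by Fubini's theorem.

If the lengths do not add up, expand $\tau_{C',C}$ along a minimal gallery starting at $C'$. Let $(C_1,C_2)$ be its first step which crosses a wall separating $C''$ from $C'$. The product up to this step is
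$$\tau_{C'',C_1}\tau_{C_1,C_2}=\tau_{C'',C_2}\,\tau_{C_2,C_1}\tau_{C_1,C_2}.$$
The last two factors lift to $\CH_\sigma$, where $\sigma$ is the face between $C_1$ and $C_2$. By (1), all elements of $\CH_\sigma$ have degree at most $\ell(C_1,C_2)$. So $\tau_{C_2,C_1}\tau_{C_1,C_2}=0$, which proves (3).

\ssec{} \label{intertwiners}

It follows that $\CH$ is generated by $W$ and the $\CH_\sigma$. So it remains to show that $R$ is central in $\CH_\sigma$.

The $B$-bimodule $\CH_\sigma(C',C)$ is projective as a left module. It has a finite filtration with one quotient for each $w\in W_\sigma$, on which the right action of $b$ is the left action of $w(b)$. Distinct elements of $W_\sigma$ act differently on $A$, so they agree on no component of $X$. Hence, after extending scalars on the left to the total ring of fractions of $B$, the bimodule splits uniquely into the direct sum of these quotients. Thus the two actions of $R$ coincide, and the proposition is proved.

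\medskip

We record a by-product. Let $Q$ be the field of fractions of $R$. The summand $w=1$ is the centralizer of $B$ in $\CH_\sigma(C',C)\otimes_RQ$. It contains a unique element $J_{C',C}$ with symbol $\tau_{C',C}$, the standard intertwining operator. By uniqueness, these elements do not depend on $\sigma$, commute with $\CE$, and are permuted by $W$. They satisfy $J_{C'',C'}J_{C',C}=J_{C'',C}$ whenever the three chambers are adjacent to $\sigma$ and the lengths add up.

The product $J_{C,C'}J_{C',C}$ lies in the center $B\otimes_RQ$ of $\CE\otimes_RQ$. For generic $\rho\in X$, the operator $J_{C',C}$ gives a map $\ind^\sigma_C(\rho)\to\ind^\sigma_{C'}(\rho)$, which is non-zero because its symbol is. By (B3), $J_{C,C'}J_{C',C}$ is invertible, and so is $J_{C',C}$.

\section{Proof of Theorem \ref{center}}

\ssec{} \label{criterion}

We will use the following result of ring theory. Let $\CH$ be a finitely generated Noetherian $\BC$-algebra of finite global dimension which satisfies a polynomial identity. Suppose that all its simple modules have projective dimension $e$. Then $\CH$ is a finite product of prime algebras and is finite over its center (\cite{SZ}, Theorem 5.6; see also the remarks in \cite{SV}, Sect. 4). Moreover, its global dimension is $e$; the center is finitely generated, normal, of pure dimension $e$, and has rational singularities; and $\CH$ is a Cohen--Macaulay module over it (\cite{SV}, Theorems 1.1 and 2.3).

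We will check the hypotheses with $e=2d$. General facts on filtered rings and polynomial identities can be found in \cite{MR}.

\ssec{} \label{toric}

We first study $\gr\CH$. Identify $\Lambda$ with its lattice of translations. The number $\|\lambda\|=\ell(\lambda C,C)$ does not depend on $C$. It has the form $\sum_\alpha m_\alpha|\alpha(\lambda)|$, where $\alpha$ runs over the directions of the walls and $m_\alpha>0$, and we extend it to a norm on $\Lambda_\BR$. The hyperplanes $\alpha=0$ cut $\Lambda_\BR$ into closed $d$-dimensional cones $\kappa$.

Put $\vartheta_\lambda=\lambda^{-1}\tau_{\lambda C,C}\in\gr\CH(C,C)$, for all $C$ at once. By Proposition \ref{graded}, these elements commute with $\CE$ and with all $\tau_{C',C}$, and $w\vartheta_\lambda w^{-1}=\vartheta_{w(\lambda)}$. The product $\vartheta_\lambda\vartheta_\mu$ is $\vartheta_{\lambda+\mu}$ if $\lambda$ and $\mu$ lie in a common cone, and is zero otherwise. So they span a commutative algebra $\Theta$, whose spectrum is the union of the toric varieties $\Spec\BC[\Lambda\cap\kappa]$. The algebra $R\otimes\Theta^W$ is central in $\gr\CH$.

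\begin{lem} \label{CM}
$\gr\CH$ is a finite Cohen--Macaulay module over $R\otimes\Theta^W$, of pure dimension $2d$.
\end{lem}

\begin{proof}
As a module over $R\otimes\Theta$, it is a finite sum of modules $\CE\otimes P$, where $P$ is spanned by the elements $p_\lambda=\lambda^{-1}\tau_{\lambda C',C}$ for fixed $C,C'$. By (B1), it suffices to show that $P$ is a finite Cohen--Macaulay $\Theta$-module of pure dimension $d$.

Choose rational points $y\in C$ and $y'\in C'$ such that none of the vectors $v_\lambda=y'+\lambda-y$ lies on a hyperplane $\alpha=0$. The function $\delta(\lambda)=\|v_\lambda\|-\ell(\lambda C',C)$ is bounded and has bounded denominators, so it takes finitely many values.

If $\mu$ lies in the cone containing $v_\lambda$, then $\vartheta_\mu p_\lambda=p_{\lambda+\mu}$ and $\delta(\lambda+\mu)=\delta(\lambda)$. For any other $\mu$, either $\vartheta_\mu p_\lambda=0$, or $\vartheta_\mu p_\lambda=p_{\lambda+\mu}$ and $\delta(\lambda+\mu)<\delta(\lambda)$. Hence $\delta$ defines a finite filtration of $P$ with associated graded module
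$$\bigoplus_\kappa\BC[(v_0+\Lambda)\cap\kappa].$$
The $\kappa$-th term is a direct summand of $\BC[\frac1a\Lambda\cap\kappa]$ for some integer $a$. This ring is finite over $\BC[\Lambda\cap\kappa]$, and Cohen--Macaulay by Hochster's theorem.
\end{proof}

It follows that $\CH$ is finitely generated and Noetherian. Let $V$ be a finite-dimensional $\CH$-module, with a good filtration. Then $\gr V$ is killed by a central sequence of length $2d$ which is regular on $\gr\CH$. So $\Ext^i(\gr V,\gr\CH)=0$ for $i<2d$, and therefore
\begin{equation} \label{depth}
\Ext^i_\CH(V,\CH)=0\quad\text{for }i<2d.
\end{equation}

\ssec{} \label{resolution}

Next we show that the global dimension of $\CH$ is at most $2d$. We view an $\CH$-module $V$ as a functor $C\mapsto V(C)$. For a face $\sigma$ put $V_\sigma=\CH\otimes_{\CH_\sigma}V$. If $\sigma'\subset\ol\sigma$, then $\CH_\sigma\subset\CH_{\sigma'}$, and we get a map $V_\sigma\to V_{\sigma'}$. The group $W$ acts by the maps $V_\sigma\to V_{w\sigma}$, $h\otimes v\mapsto hw^{-1}\otimes wv$. Consider the complex of cellular chains
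$$K_i=\Big(\bigoplus_{\dim\sigma=i}V_\sigma\otimes{\rm or}_\sigma\Big)_W,\qquad0\leq i\leq d,$$
where ${\rm or}_\sigma$ is the orientation line. We claim that it is a resolution of $V$.

Fix a chamber $C_0$, and lift each $\tau_{C_0,C}$ to $T_C\in\CH(C_0,C)$. For a face $\sigma$, let $C(\sigma)$ be the adjacent chamber which lies on the same side as $C_0$ of every wall containing $\sigma$. For all $C$ adjacent to $\sigma$ we have $\ell(C_0,C)=\ell(C_0,C(\sigma))+\ell(C(\sigma),C)$. So, by Proposition \ref{graded}, $\CH(C_0,-)$ is a free filtered right $\CH_\sigma$-module on the elements $T_{C(w\sigma)}w$, for $w\in W/W_\sigma$. Taking coinvariants, we obtain
$$K_i(C_0)=\bigoplus_{\dim\sigma=i}T_{C(\sigma)}\otimes V(C(\sigma))\otimes{\rm or}_\sigma.$$

Filter this complex by $\ell(C_0,C(\sigma))$. Let $C=C(\sigma)$ and $\sigma'\subset\ol\sigma$. If $C(\sigma')\neq C$, then $T_C$ lies in $T_{C(\sigma')}\CH_{\sigma'}$ up to terms of lower degree. So the image of $T_C\otimes v$ in $V_{\sigma'}$ lies in a lower step of the filtration. Therefore the associated graded complex is the sum, over all $C$, of the cellular chains of the pair $(\ol C,\partial_0C)$ with coefficients in $V(C)$. Here $\partial_0C$ is the union of the faces $\sigma\subset\ol C$ with $C(\sigma)\neq C$.

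The set $\partial_0C$ is the part of the boundary of the polytope $\ol C$ that is visible from a point of $C_0$. It is contractible for $C\neq C_0$ and empty for $C=C_0$. This proves the claim.

By the freeness just noted, $\CH\otimes_{\CH_\sigma}-$ is exact, and it preserves projectives. So $V_\sigma$ has projective dimension at most $d$, by (B2). Each $K_i$ is a finite sum of direct summands of such modules, since the stabilizers of faces in $W$ are finite. Hence $V$ has projective dimension at most $2d$.

\ssec{} \label{generic}

Now we describe $\CH$ over a dense open subset of $\CX_\fs$. Let $W^t\subset W$ be the subgroup which acts trivially on $A$, that is, by translations on $\BA$. It is abelian, since the Kottwitz homomorphism of the centralizer of $A$ in $L$ is injective on it. Put $\ol W=W/W^t$ and $\CM=\CE\rtimes W^t$.

All simple $\CM$-modules have the same dimension $m$. Indeed, by Clifford theory such a module is given by a point $\rho\in X$ and an irreducible projective representation of its stabilizer in $W^t$, with a certain cocycle. As the stabilizer is abelian, the dimension depends only on $\rho$. Unramified characters are $W^t$-invariant, so twisting $\rho$ changes neither the stabilizer nor the cocycle. Finally, $W$ permutes the components of $X$ transitively.

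Choose $0\neq f\in R$ with two properties. First, the operators $J_{C',C}$ of Sect. \ref{intertwiners} and their inverses are defined over $R[1/f]$. Second, no element of $W-W^t$ fixes a point of $X$ at which $f\neq0$.

Choose also a vector $v\in\Lambda_\BR$ parallel to no wall. For chambers $C,C'$ separated by one wall, put $\ol J_{C',C}=J_{C',C}$ if $v$ points from the side of $C$ to the side of $C'$, and $\ol J_{C',C}=J_{C,C'}^{-1}$ otherwise. The loop around a face of codimension 2 consists of two minimal galleries with the same ends, both directed along $v$. So the product of the $\ol J$ around it is $1$. Since $\BA$ is simply connected, we obtain a transitive system of isomorphisms $\ol J_{C',C}$ between all chambers. It commutes with $\CE$ and is $W^t$-equivariant.

Thus $\CH[1/f]$ is the algebra of $k\times k$ matrices over $\CH'=\CH(C,C)[1/f]$, where $k$ is the number of chambers modulo $\Lambda$. Up to a unit of $B[1/f]$, the element $\ol J_{C',C}$ is the product of the $J$'s along a minimal gallery, and this product has symbol $\tau_{C',C}$. So the invertible elements $\theta_w=\ol J_{C,wC}\,w$ form a basis of $\CH'$ over $\CE[1/f]$. They multiply as in $W$ up to units of $B[1/f]$, and exactly so on $W^t$. Hence $\CH'$ contains $\CM[1/f]$ and is free of rank $|\ol W|$ over it.

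In particular, $\CH[1/f]$ is a finite module over the commutative subring $R[1/f][\Lambda]$. So it satisfies a polynomial identity, and so does its subalgebra $\CH$. Therefore all simple $\CH$-modules are finite-dimensional. By \eqref{depth} and Sect. \ref{resolution}, they have projective dimension exactly $2d$, and Sect. \ref{criterion} applies.

Let $R_0\subset R$ be a Noether normalization. The algebra $\CH$ is flat over $R_0$, and $Z$ is a direct summand of $\CH$ via the reduced trace. So $\CZ_\fs$ is flat over $R_0$, and the fibers of $\CZ_\fs\to\CX_\fs$ have pure dimension $d$. They are non-empty, since $\fm\CH\neq\CH$ for every $\fm$.

\ssec{}

It remains to prove the Azumaya property. Put ${\mathsf n}=k\,m\,|\ol W|$. A simple $\CH'$-module contains a simple $\CM$-submodule $V_0$, and is the sum of the $\theta_wV_0$ over $w\in\ol W$. These have disjoint supports in $X$, by the choice of $f$. So all simple $\CH[1/f]$-modules have dimension ${\mathsf n}$. If ${\mathsf n}=1$, then $\CH$ is commutative, so assume ${\mathsf n}>1$.

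There is a parallel statement for $\gr\CH$. The points of the open tori of $\Spec\Theta$ with trivial stabilizer in $\ol W$ form a dense open subset. Choose $f'\in\Theta^W$ which vanishes on its complement, but on no component. We claim that a simple $\gr\CH$-module $V$ on which $f'\neq0$ has dimension at least ${\mathsf n}$.

Indeed, $\Theta$ has at least $|\ol W|$ generalized eigenspaces in $V$. Consider one whose eigenvalue lies in the torus of the cone $\kappa$, and take $v$ in the interior of $\kappa$. On this eigenspace the $\vartheta_\lambda$, $\lambda\in\kappa$, are invertible. If $C\to C'$ crosses one wall along $v$, then $\tau_{C',C}$ is both a left and a right factor of such a $\vartheta_\lambda$, so it is invertible too. The construction of Sect. \ref{generic}, with $\tau$ in place of $J$, makes the eigenspace a module over $k\times k$ matrices over $\CM$. Its dimension is therefore at least $km$, and the claim follows.

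Let $\ol\CH$ be the quotient of $\CH$ by the ideal generated by the values of the standard identity of degree $2{\mathsf n}-2$. By the Artin--Procesi theorem, $\CH$ is Azumaya outside the support of $\ol\CH$ in $\CZ_\fs$. This support lies over the divisor $f=0$.

The algebra $\gr\ol\CH$ satisfies the same multilinear identity, so its simple modules have dimension less than ${\mathsf n}$. By the claim, it is killed by a power of $f'$. Hence $\ol\CH/\fm\ol\CH$ has Gelfand--Kirillov dimension at most $d-1$ for every $\fm$. So the support of $\ol\CH$ has dimension at most $2d-2$.

We conclude as in \cite{BG}. Over the smooth locus of $\CZ_\fs$, the Cohen--Macaulay module $\CH$ is locally free. There $\CH\otimes_Z\CH^{\rm op}\to\End_Z(\CH)$ is a map of vector bundles of equal rank which is an isomorphism in codimension one. Hence it is an isomorphism on the whole smooth locus. This proves Theorem \ref{center}.

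\end{document}
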